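# A sharp threshold for polluted bootstrap percolation in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each site of $\mathbb Z^d$ is permanently closed with probability $q$ and initially occupied with probability $p$. Any other site becomes occupied once $d$ of its neighbours are occupied. For every $d\ge2$ we prove that there is a constant $\lambda_d\in(0,\infty)$ such that, as $p\to0$, the final density jumps from $1$ to $0$ at $q=(\lambda_d+o(1))p^d$. Along the way we prove Morris's conjecture that, for thresholds below $d$, sparse pollution cannot stop growth for any $p>0$.

## 1. Introduction

Let $d\ge 2$. Each site of $\mathbb Z^d$ is independently *closed* with probability $q$, *initially occupied* with probability $p$, and empty otherwise. Sites that are not closed are *open*.

Under the *standard rule* with threshold $r$, an empty site becomes occupied once $r$ of its nearest neighbours are occupied. Under the *modified rule*, it needs occupied neighbours in $r$ different coordinate directions. Closed and occupied sites never change. Unless a time is mentioned, "occupied" means eventually occupied. Let $p_c(q)$ be the infimum of those $p$ for which there is an infinite occupied cluster.

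### Previous results

- Gravner and McDonald [GM] treated the standard rule with $d=r=2$. As $p\to0$, the final density tends to $1$ if $q<cp^2$ and to $0$ if $q>Cp^2$.
- Morris [M, Conjecture 4.6] conjectured that $p_c(q)=0$ for small $q$ whenever $r<d$. Gravner and Holroyd [GH] proved this for $r=2$.
- For $d=r=3$, Gravner, Holroyd and Sivakoff [GHS] proved that the density tends to $1$ if $q=o(p^3/\log^3(1/p))$.
- For all $r=d\ge2$, Ding, Yang and Zhuang [DYZ] proved that the density tends to $0$ if $q\ge Cp^d$.

The authors of [DYZ] list two statements as open: Morris's conjecture for $r\ge3$, and $p_c(q)=q^{1/d+o(1)}$ for $r=d\ge4$. They report that Gravner, Hartarsky, Holroyd, Sivakoff and Szabó are writing proofs of both. They also suggest the stronger statement that $p_c(q)/q^{1/d}$ converges. We prove this stronger statement.

### Results

**Theorem 1.** For every $d\ge2$ there is $\lambda_d\in(0,\infty)$ with the following property. Consider the standard rule with $r=d$, fix $\varepsilon>0$, and let $p\to0$.

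1. If $q\le(\lambda_d-\varepsilon)p^d$, the origin lies in an infinite occupied cluster with probability tending to $1$.
2. If $q\ge(\lambda_d+\varepsilon)p^d$, the origin is occupied with probability tending to $0$. For small $p$ there is almost surely no infinite occupied cluster.

In particular, $p_c(q)\sim(q/\lambda_d)^{1/d}$ as $q\to0$.

To my knowledge this is new in every dimension, including $d=2$. For $d\ge3$, even the order of magnitude of $p_c(q)$ goes beyond the proved and announced results above. The constant $\lambda_d$ is the critical intensity of a continuum model defined in Section 3; we do not evaluate it. The theorem is false for the modified rule, which has a logarithmic correction when $d=2$ [GHLS].

The proof needs Morris's conjecture for the modified rule. I have not seen a proof, so I give one, without claiming priority over the announcement above.

**Theorem 2.** Let $1\le r<d$, with either rule. There is $C=C(d)$ such that, for every $p>0$, the origin lies in an infinite occupied cluster with probability at least $1-Cq$.

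### Method

Our growth argument shares an idea with Blanquicett's beams process [B]. One singles out a direction, covers a set that is hard to describe by a set closed under an auxiliary *subcritical* bootstrap rule, and closes the cover again after each step. Small clusters for the auxiliary rule then control the original process.

Blanquicett covers the occupied set in order to rule out growth. We cover the *never occupied* set in order to prove growth. In Section 2 the auxiliary rule is oriented two-neighbour percolation. In Section 4 a beam is cleared column by column, and what survives at its ends is governed by a subcritical process of corners.

Sections 5 and 6 show that growth is blocked as soon as the corner process stops being subcritical. They use the booster method of Friedgut and Bourgain [F], Lipschitz surfaces as in [DDGHS], and the protecting orthants and threshold-two comparison of [GHS]. Section 2 also uses a multiscale decomposition in the style of Gács [G] and Schonmann's induction on dimension [S].

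### Conventions

We write $|\cdot|$ for the $\ell^\infty$ norm and $B(x,\rho)$ for its closed balls. Inequalities between vectors are coordinatewise, $\mathbf 1=(1,\dots,1)$, and $\mathbb N$ contains $0$. A set is *$\ast$-connected* if it is connected by steps of norm $1$.

Let $Z$ be the set of closed sites. We realise the initially occupied set as $A\setminus Z$, where $A$ is a Bernoulli set independent of $Z$. From now on $p$ denotes the density of $A$. This changes $p$ by a factor $1-q$, which affects neither theorem: in Theorem 1, monotonicity lets us assume $q=\Theta(p^d)$.

## 2. Proof of Theorem 2

By monotonicity it suffices to treat the modified rule with $r=d-1$. For $0\le m\le d$ and $k\ge 0$, set
$$t_m=6^{d-m},\quad T_m=6^d(40d)^m,\quad \Lambda=256d^2T_d,\quad L_0=1,\quad L_{k+1}=2^k\Lambda L_k .$$

### 2.1 Decomposing the closed set

Let $Z_0=Z$. Let $Z_{k+1}$ consist of those $z\in Z_k$ for which some $z'\in Z_k$ satisfies $L_k<|z-z'|\le L_{k+1}/4$.

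By induction, the event $\{z\in Z_k\}$ depends only on $Z\cap B(z,L_k/2)$. Hence $\mathbb P(0\in Z_{k+1})\le L_{k+1}^d\,\mathbb P(0\in Z_k)^2$, and so
$$\mathbb P(0\in Z_k)\le(Dq)^{2^k},\qquad D=\prod_{j\ge1}L_j^{d2^{-j}}<\infty .$$
Taking $C\ge 2D$, we may assume $Dq\le1/2$. Then almost surely every $z\in Z$ has a finite *level* $k(z)=\max\{k:z\in Z_k\}$. Define
$$W_k(t)=\bigcup_{z\in Z:\ k(z)\le k}B(z,tL_{k(z)}),\qquad W(t)=\bigcup_kW_k(t),\qquad W_{-1}(t)=\emptyset .$$
A union bound gives
$$\mathbb P\big(0\in W(T_d)\big)\le\sum_k(3T_dL_k)^d(Dq)^{2^k}\le Cq. \tag{1}$$

Two sites of level $k$ are at distance at most $L_k$ or more than $L_{k+1}/4$. They therefore fall into *islands* of diameter at most $L_k$. Call the $tL_k$-neighbourhood of such an island a *$t$-blob of level $k$*. For $1\le t\le T_d$, these blobs have diameter at most $3tL_k$ and are more than $L_{k+1}/8$ apart.

A path is *monotone* if its steps lie in $\{\sigma_1e_1,\dots,\sigma_de_d\}$ for some $\sigma\in\{\pm1\}^d$.

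**Lemma 3.** Let $1\le t\le T_d$.

(a) Every $\ast$-connected subset of $W_k(t)$ has diameter at most $4tL_k$.

(b) A monotone path with $n$ sites has at most $8dtL_k+n/(4d)$ sites in $W_k(t)$.

(c) Suppose $x\notin W(40dt)$. Then $\ast$-connected subsets of $W(t)\cap B(x,n)$ have diameter at most $n/8$. Every axis-parallel segment of $n$ sites in $B(x,n)$ has at most $n/2$ sites in $W(t)$.

*Proof.* (a) For $k=0$ the set lies in one blob. For $k\ge1$, the pieces outside the level-$k$ blobs have diameter at most $4tL_{k-1}$ by induction, so they cannot join two blobs. The diameter is therefore at most $3tL_k+2(4tL_{k-1}+1)\le4tL_k$.

(b) The path meets at most $1+8n/L_{j+1}$ blobs of level $j$. By monotonicity it has at most $4dtL_j$ sites in each. Sum over $j\le k$, using $\sum_{j\le k}L_j\le 2L_k$ and $\sum_jL_j/L_{j+1}=2/\Lambda$.

(c) If a $t$-blob of level $k$ meets $B(x,n)$, then $40dtL_k<n+tL_k$, so $32dtL_k<n$. Apply (a) and (b) with the largest such $k$. ∎

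### 2.2 The subcritical cover

For $\sigma\in\{\pm1\}^d$, let $[X]_\sigma$ be the closure of $X$ under the following rule: add $x$ if at least two of the sites $x-\sigma_ie_i$ are present.

**Lemma 4.** If $1\le t\le T_d/6$, then $[W(t)]_\sigma\subset W(5t)$.

*Proof.* Take $\sigma=\mathbf 1$ and put $S_k=[W_k(t)]_\sigma$. It suffices to show $S_k\subset W_k(5t)$, which we do by induction on $k$. Let $\Delta=S_k\setminus S_{k-1}$. We show that each $x\in\Delta$ lies in a $5t$-blob of level $k$, by a second induction on the time at which $x$ joins $S_k$.

Sites of $\Delta$ present at time $0$ lie in $t$-blobs of level $k$. Any other $y\in\Delta$ has two lower neighbours $y-e_j$ that joined earlier. At least one of them lies in $\Delta$, since $S_{k-1}$ is closed under the rule.

Suppose $x\in\Delta$ joins at a positive time, and fix a direction $i$. Follow such earlier neighbours in $\Delta$, avoiding the step $-e_i$ whenever possible. This gives a monotone path $x=x^0,\dots,x^n$ that ends in a $t$-blob of level $k$. The step $-e_i$ is used only at sites adjacent to $S_{k-1}$, and these lie in $W_{k-1}(6t)$. By Lemma 3(b), it is used at most $tL_k+n/(4d)$ times.

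By the second induction, $x^1,\dots,x^n$ lie in $5t$-blobs of level $k$. These blobs are far apart, so a single blob contains these sites for all $d$ choices of $i$. Fix $z$ in its island, and let $\mu=\max_l(x_l-z_l)$. Each path has $|x^n-z|\le2tL_k$, and hence $n\le d\mu+2dtL_k$. Therefore
$$-2tL_k\le x_i-z_i\le3tL_k+\frac n{4d}\le\frac72tL_k+\frac\mu4 .$$
Maximising over $i$ gives $\mu\le5tL_k$. Thus $|x-z|\le5tL_k$. ∎

### 2.3 Filling boxes

Let $I\subset[d]$ have $m\ge1$ elements. An *$I$-box of size $n$* is a product of integer intervals, with $n$ or $n+1$ sites in each direction of $I$ and one site in each other direction. It is *clean* if it lies in $B(x,n)$ for some $x\notin W(T_m)$.

A subset $H$ of an $I$-box $Q$ is *stable in $Q$* if every $y\in H\setminus W(t_m)$ satisfies two conditions:

- $y\notin A$;
- there are two directions $i\in I$ for which neither of $y\pm e_i$ lies in $Q\setminus H$.

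Call $Q$ *filled* if every set stable in $Q$ lies in $W(5t_m)$. Given $Z$, this event depends only on $A\cap Q$. It holds if $Q\subset A$, and it always holds if $m=1$.

**Lemma 5.** Let $m,n\ge2$. Let $Q$ and $Q'=Q\cup F$ be $I$-boxes of size $n$, where $F$ is one additional layer in a direction $j\in I$. Suppose $Q'$ contains a site outside $W(T_1)$. If $Q$ is filled, and $F$ is filled as an $(I\setminus\{j\})$-box, then $Q'$ is filled.

*Proof.* Let $H$ be stable in $Q'$. Then $H\cap Q$ is stable in $Q$, so it lies in $W(5t_m)$.

If $y\in H\cap F$ lies outside $W(t_{m-1})=W(6t_m)$, then its neighbour in $Q$ is not in $H$. So $j$ is not one of its two directions. Hence $H\cap F$ is stable in $F$, and $H\subset W(5t_{m-1})\subset W(T_0)$.

By Lemma 3(c), no component $H'$ of $H$ meets two opposite faces of $Q'$ in a direction of $I$. Choose $\sigma$ so that $y-\sigma_ie_i\in Q'$ for all $y\in H'$ and $i\in I$. By stability, for each $y\in H'\setminus W(t_m)$, two of these neighbours lie in $H'$. Induction on $\sigma\cdot y$ gives $H'\subset[W(t_m)]_\sigma$. By Lemma 4, $H'\subset W(5t_m)$. ∎

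The last step is why the cover does not deteriorate as layers are added.

Fix $p>0$. Let $f_m(n)$ be the supremum of $\mathbb P(Q\text{ is not filled}\mid Z)$, taken over all $Z$ with finite levels and all clean $m$-dimensional boxes $Q$ of size $n$.

**Lemma 6.** For each $m$, $f_m(n)$ decays faster than every power of $n$.

*Proof.* We have $f_1=0$. Let $m\ge2$, assume the claim for $m-1$, and put $\eta(K)=m\sum_{j\ge K}f_{m-1}(j)$.

Suppose $x\in R\subset R'$, where $x\notin W(T_{m-1})$, $R$ is an $m$-dimensional cube of side $K\ge2$, and $R'$ is a box of size at least $K$ with the same directions. Grow $R$ to $R'$ one layer at a time, keeping the side lengths within $1$ of each other. For each $j\ge K$ this uses at most $m$ layers of size $j$. Each of them lies in $B(x,j)$ and is therefore clean. Lemma 5 gives:

(†) On an event that depends only on $A\cap(R'\setminus R)$ and has probability at least $1-\eta(K)$, if $R$ is filled then so is $R'$.

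Fix $K\ge 2$ with $\eta(K)\le1/2$. Let $Q$ be clean of large size $n$, and put $\ell=\lfloor\sqrt n\rfloor$. By Lemma 3(c), a segment in $Q$ contains at least $\sqrt n/4$ sites outside $W(T_{m-1})$ at mutual distances at least $2\ell$. Around each of these sites choose nested cubes in $Q$ of sides $K$ and $\ell$.

The larger cubes are disjoint. By (†), they are filled independently, each with probability at least $p^{K^m}/2$. Applying (†) again, from each larger cube to $Q$, gives
$$f_m(n)\le(1-p^{K^m}/2)^{\sqrt n/4}+n\,\eta(\ell).\qquad∎$$

*Proof of Theorem 2.* Condition on $Z$, and suppose $0\notin W(T_d)$. Let $H$ be the set of sites that are never occupied. Each cube $B(0,n)$ is clean, and $H\cap B(0,n)$ is stable in it. By Lemma 6, almost surely $H\subset W(5)$. In particular, the origin is occupied.

Suppose its occupied cluster within the plane $\mathbb Z^2\times\{0\}^{d-2}$ were finite. Then a $\ast$-circuit in $H$ would surround the origin. If $n$ is the largest norm of a site on this circuit, the circuit has diameter at least $n$. This contradicts Lemma 3(c). The theorem now follows from (1). ∎

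## 3. The corner process

From now on we use the standard rule with $r=d$.

A *marked configuration* is a locally finite set of points $z\in\mathbb R^d$. Each point carries positive numbers $\xi_{j,w}(z)$, indexed by $j\in[d]$ and $w\in\{0,1,2\}^d$ with $w_j=0$. We use two examples.

- The *lattice configuration* has point set $Z$ and marks $\xi_{j,w}(z)=\min\{t\ge3:z+w+te_j\in A\}$.
- Under $P_{\lambda,\mu}$, the points form a Poisson process of intensity $\lambda$, and the marks are independent exponentials of mean $\mu$.

Write $P_\lambda=P_{\lambda,1}$. Dividing all lengths by $\mu$ turns $P_{\lambda,\mu}$ into $P_{\lambda\mu^d}$.

A *corner at $z$* is a pair $c=(z,J)$, where $z$ is a point of the configuration and $\emptyset\ne J\subset[d]$. In the lattice it represents the set
$$O_c=\bigcup_{i\in J}(z+e_i+\mathbb N^d).$$
Let $E(J,j)=\{0\}$ if $j\in J$, and $E(J,j)=\{e_i:i\in J\}$ otherwise. The edges of $O_c$ in direction $j$ lie on the lines through $z+w$ with $w\in E(J,j)$. An edge is destroyed by an occupied site on it, or next to it on the inside. Accordingly, the *arm* of $c$ in direction $j$ is
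$$a_j(c)=\min\{\xi_{j,w}(z),\ \xi_{j,w+e_l}(z):\ w\in E(J,j),\ l\ne j\}.$$

A corner at $z'$ is a *$j$-support* of $c$ if
$$z'_j\le z_j+a_j(c)\qquad\text{and}\qquad z'_l<z_l\ \text{ for all }l\ne j. \tag{2}$$
Informally, it hides the edges of $c$ in direction $j$ before they are destroyed.

Let $b\in\mathbb R^d$. A finite set $M$ of corners is *$b$-pinned* if each $c\in M$ at a point $z\le b$ has a $j$-support in $M$ for every $j$ with $z_j+a_j(c)<b_j$.

Let $\mathcal P_n$ be the event that, for some $b\in[0,n]^d$, there is a $b$-pinned set of corners in $[0,n]^d$ that has a corner at a point $z\le b$ with $|b-z|\ge n/10$. Define
$$\lambda_d=\sup\{\lambda:\ P_\lambda(\mathcal P_n)\to0\text{ as }n\to\infty\}.$$
Note that $P_\lambda(\mathcal P_n)$ is nondecreasing in $\lambda$.

Call the numbers $z_j$ and $z_j+\xi_{j,w}(z)$ the *$j$-heights* of a configuration. The order of the heights determines all support relations.

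**Lemma 7.** Let $\lambda,\mu$ range over a compact subset of $(0,\infty)$. Let $q=\lambda\delta^d$, $p=\delta/\mu$ and $1\le\rho\le\log^3(1/\delta)$. Let $\omega_\delta$ be the lattice configuration with all lengths multiplied by $\delta$. It can be coupled with $\omega\sim P_{\lambda,\mu}$ so that the following hold with probability $1-o(1)$, uniformly as $\delta\to0$.

- The points of the two configurations in $B(0,\rho)$ are in bijection, and corresponding heights differ by at most $\sqrt\delta$.
- For each $j$, the $j$-heights of these points of $\omega$ are at least $3\sqrt\delta$ apart.

In particular, the heights have the same order in both configurations, and the lattice $j$-heights are at least $3$ lattice units apart. We may also require that positions relative to a bounded number of prescribed hyperplanes and heights are preserved.

*Proof.* Match closed sites with Poisson points in the corresponding cells of side $\delta$. This fails with probability $O(\rho^d\delta)$. With high probability the number of points is at most a fixed power of $\log(1/\delta)$. The probability that two $j$-heights of $\omega$ are within $O(\sqrt\delta)$ of each other is $O(\rho^{2d}\sqrt\delta)$. The same bound applies to the prescribed hyperplanes and heights.

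When the coordinates of the points are separated in this way, any two of the half-lines that define the lattice marks share at most one site. Give each half-line its own independent copy of the shared sites. This changes a mark with probability at most $p$ times a power of $\log(1/\delta)$.

The marks are now independent, and can be written as $3+\lfloor X/\log\frac1{1-p}\rfloor$ with $X$ standard exponential. After multiplication by $\delta$, this differs from $\mu X$ by $O(\delta(1+X))$. ∎

Call a set of corners *reduced* if none of its corners lies strictly above another in all coordinates. Deleting all such corners from a witness of $\mathcal P_n$ leaves a witness, because a support can be replaced by any corner strictly below it. In a reduced set, every $j$-support satisfies $z'_j\ge z_j$.

**Lemma 8.** Let $\alpha=(80d)^{-d}/\lambda$. With $P_\lambda$-probability tending to $1$, every reduced witness $(b,M)$ of $\mathcal P_n$ has a corner at a point $z\le b$ with
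$$\Psi(z):=\prod_i(b_i-z_i)>\alpha n^d .$$
Consequently $\lambda_d\ge(80d)^{-d}$.

*Proof.* Take a corner of $M$ at $z^0\le b$ with $b_j-z^0_j\ge n/10$, and put $T=n/20$. Follow $j$-supports $z^0,z^1,\dots,z^k$ until the arm first reaches height $z_j^0+T$. Along this chain the $j$th coordinate increases and the others decrease. Also $b_j-z^k_j\ge T$, so
$$\Psi(z^k)\ge T\prod_{l\ne j}(z^0_l-z^k_l).$$

We bound the expected number of chains for which the right side is at most $\alpha n^d$. A given point has a corner with $a_j\ge t$ with probability at most $2^de^{-t}$. So, given the positions, the arms are long enough with probability at most $2^{d(k+1)}e^{-T}$.

Given $z^0$ and $z^k$, the $m=k-1$ intermediate points lie in a box of volume at most $\alpha n^d$ and are monotone in every coordinate. Such tuples have measure at most $(\alpha n^d)^m/m!^d$. Including the case $k=0$, the expected number is at most
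$$O(n^{2d})\,e^{-T}\sum_{m\ge0}\frac{(2^d\lambda\alpha n^d)^m}{m!^d}\le O(n^{2d})\exp\Big(-\frac n{20}+2d(\lambda\alpha)^{1/d}n\Big)\to0 .$$
Finally, $\Psi\le n^d$, so $P_\lambda(\mathcal P_n)\to0$ whenever $\alpha\ge1$. ∎

## 4. Growth below $\lambda_d$

Fix $\lambda<\lambda_d$, and let $q=\lambda p^d$. We will add to $A$ an independent sprinkling of density at most $p^2$. Since $p+p^2\sim p$, it suffices to prove Theorem 1(1) for this enlarged initial set.

Let $V$ be the set of open sites that are never occupied. Then $V\cap A=\emptyset$, and each site of $V$ has at most $d-1$ occupied neighbours.

Put $N=\lceil p^{-1}\log^2(1/p)\rceil$ and $Q_x=B(Nx,4N)$. Call $x\in\mathbb Z^d$ *good* if the following hold for $(Z,A)$, and for all its images under coordinate reflections about $Nx$.

- **(G1)** Any two closed sites in $B(Nx,5N)$ differ by at least $3$ in every coordinate.
- **(G2)** Every axis-parallel segment of $N$ sites in $Q_x$ meets $A$.
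- **(G3)** For every $b\in Q_x$ and every $b$-pinned set of corners in $Q_x$, all its corners at points $z\le b$ satisfy $|b-z|<N$.

A site $x$ is good with probability tending to $1$. Indeed, (G1) follows from Lemma 7, and (G2) from a union bound. For (G3), use Lemma 7 with $\delta=p$. If (G3) fails, move each coordinate of $pb$ by $O(\sqrt p)$ so that it keeps its place among the heights. This gives a translate of the event $\mathcal P_n$ in the Poisson configuration, with $n=9pN\to\infty$. That event has probability $o(1)$ because $\lambda<\lambda_d$.

**Lemma 9.** Suppose $0$ is good. Let $R=\prod_i[1,b_i]\subset Q_0$, and suppose $y-e_i\notin V$ whenever $y\in R$ and $y_i=1$. Then $|b-v|<N$ for all $v\in V\cap R$.

*Proof.* Let $Y$ be the set of minimal elements of $V\cap R$. None of the $d$ lower neighbours of $y\in Y$ is in $V$, so one of them is closed. Call it $z(y)$; it is unique by (G1). For each site $z$ arising in this way, put $J(z)=\{i:z+e_i\in Y\}$. By (G3), it suffices to show that the corners $c=(z,J(z))$ form a $b$-pinned set.

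Fix $c$ and $j$. Choose $w\in E(J(z),j)$ attaining the minimum in $a_j(c)$. Put $y=z+e_j$ if $j\in J(z)$, and $y=z+w$ otherwise. Then $y\in Y$, and $y$ lies on the line $z+w+\mathbb Ze_j$. By (G1), $z$ is the only closed site of $B(0,5N)$ on or adjacent to this line.

Let $t\ge1$ be least such that $y+te_j\notin R$, or $y+te_j\ge y'$ for some $y'\in Y\setminus\{y\}$. For $0\le s<t$, the site $y+se_j$ has $d-1$ lower neighbours that are open and not in $V$, and hence occupied. For $s=0$ these are the lower neighbours other than $z$. For $s\ge1$ they are the lower neighbours in directions other than $j$.

By induction on $s$, each of these sites $y+se_j$ lies in $V$, and so do all its upper neighbours. None of them is in $A$, so
$$z_j+a_j(c)\ge y_j+t.$$

If $y+te_j\notin R$, then $z_j+a_j(c)>b_j$ and no support is needed. Otherwise put $z'=z(y')$. Since $y$ is minimal, $y'_j>y_j$. If $z'=z$, this forces $y'=z+e_j$; but then $j\in J(z)$ and $y=y'$, a contradiction. So $z'\ne z$.

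For $l\ne j$ we have $z'_l\le y_l\le z_l+1$, and hence $z'_l<z_l$ by (G1). Also $z'_j\le y_j+t\le z_j+a_j(c)$. Thus the corner at $z'$ is a $j$-support of $c$. ∎

Call $x$ *cleared* if every $v\in V\cap Q_x$ satisfies $|v_i-Nx_i|>N$ for all $i$.

**Lemma 10.** If $x$ is good and has cleared neighbours in $d-1$ different directions, then $x$ is cleared.

*Proof.* Take $x=0$. Relabel the coordinates so that the directions are $1,\dots,d-1$. Then $V$ misses the cross-sections $Q_0\cap\{y_i=0\}$ for $i<d$. These cut $Q_0$ into $2^{d-1}$ beams parallel to $e_d$. We claim that $V$ also misses $Q_0\cap\{y_d=0\}$.

Suppose not. After reflection, $V$ has a site in this cross-section whose first $d-1$ coordinates are positive. Let $v$ be a minimal such site. Then
$$v-e_i+te_d\notin V\qquad\text{for all }i<d\text{ and }|t|\le3N. \tag{3}$$
If $v_i=1$, this holds by hypothesis. Otherwise, the case $t=0$ follows from minimality. The other cases follow from Lemma 9 with $b=v-e_i+4Ne_d$, and from its reflection in the last coordinate.

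By (G1), at most one closed site lies on or adjacent to the column $\{v+te_d:|t|\le3N\}$. After reflecting the last coordinate if necessary, we may assume that no such closed site has positive last coordinate and that $v+e_d\in V$. To see this, consider two cases.

- If there is such a closed site with last coordinate $0$, then $v$ has at least $d-2$ occupied neighbours among the sites in (3). So one of $v\pm e_d$ lies in $V$.
- Otherwise $v$ has $d-1$ such occupied neighbours, so neither of $v\pm e_d$ is occupied. Choose a side that has no closed site.

For $1\le t\le3N$, the site $v+te_d$ now has $d-1$ occupied neighbours by (3). By induction, all these sites $v+te_d$ lie in $V$. This contradicts (G2) and proves the claim.

Now apply Lemma 9 to $[1,4N]^d$ and its reflections. Every site of $V\cap Q_0$ is within distance $N$ of a vertex of $Q_0$, so $0$ is cleared. ∎

*Proof of Theorem 1(1).* The sites that are not good form a field with bounded range of dependence and density $o(1)$. By the domination theorem of Liggett, Schonmann and Stacey [LSS], such a field can be coupled to lie inside a Bernoulli set $Z'$ of density $o(1)$.

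For every $x$ and every $y\in Q_x$, toss an independent coin with success probability $9^{-d}p^2$, and sprinkle $y$ if it succeeds. Each site is sprinkled with probability at most $p^2$. Call $x$ a *seed* if all its coins succeed. Seeds are cleared, and they form a Bernoulli set of positive density independent of $Z'$.

Run the modified rule with threshold $d-1$, with closed set $Z'$, starting from the seeds outside $Z'$. By Lemma 10, every site it occupies is good and cleared. By Theorem 2, with probability $1-o(1)$ the origin lies in an infinite cluster of such sites.

For $x$ in this cluster, all open sites of $B(Nx,N)$ are occupied. By (G1) they form a connected set, and these sets overlap for adjacent $x$. So the origin lies in an infinite occupied cluster unless it is closed. ∎

## 5. Caps above $\lambda_d$

Let $u\in(0,1)^d$ satisfy $\sum_iu_i=1$, and let $0<\gamma<1$. An *$(n,u,\gamma)$-cap* is a set $M$ of corners in $B(0,n)$ such that:

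- some corner of $M$ is at a point $z\le0$;
- every corner of $M$ at a point with $u\cdot z<\gamma n$ has a $j$-support in $M$ for every $j$.

The cap is *local* if these supports can be chosen within distance $\log^2n$ of the corners they support.

**Proposition 11.** If $\lambda>\lambda_d$, there are $u$ and $\gamma$ such that $\sup_nP_\lambda(\text{there is an }(n,u,\gamma)\text{-cap})=1$.

We first obtain caps with positive probability, by bending an almost flat piece of a pinned set.

**Lemma 12.** If $\lambda_1>\lambda_d$, there are $u$ and $\gamma$ such that
$$\limsup_{n\to\infty}P_{\lambda_1}(\text{there is a local }(n,u,\gamma)\text{-cap})>0.$$

*Proof.* Choose $\varepsilon\in(0,1/2)$ so that $\lambda_0=(1-2\varepsilon)^d\lambda_1>\lambda_d$. Let $\alpha<1$ be given by Lemma 8 for $\lambda_0$. Put $\beta=\varepsilon\alpha^3/(24d)$ and $\rho=\beta n$.

Along a sequence $n\to\infty$, the following hold together with $P_{\lambda_0}$-probability bounded below: $\mathcal P_n$ has a reduced witness $(b,M)$; the conclusion of Lemma 8 holds; and all marks in $[0,n]^d$ are at most $(d+1)\log n$.

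*Supports are close.* Consider a corner of $M$ at $z\le b$ that requires a $j$-support. Choose a support $c'$, at $z'$, with least $j$th coordinate. We claim that $z_l\le z'_l+a_l(c')$ for each $l\ne j$. Otherwise $c'$ has an $l$-support in $M$. By (2), that corner is a $j$-support of the original corner and has a smaller $j$th coordinate, a contradiction. Since $M$ is reduced, it follows that $|z-z'|\le(d+1)\log n$.

*An almost flat piece.* Let $x^*$ maximise $\Psi$ among the positions $z\le b$ of corners of $M$. Then $\alpha n\le b_i-x_i^*\le n$ for all $i$.

For a corner of $M$ at $z\in B(x^*,3\rho)$, put $\tau_i=(z_i-x_i^*)/(b_i-x_i^*)$. Then $|\tau_i|\le3\beta/\alpha\le1/2$ and $\sum_i\log(1-\tau_i)\le0$. Hence $\sum_i\tau_i\ge-\sum_i\tau_i^2$. Let $u^*_i$ be proportional to $1/(b_i-x_i^*)$, normalised to have sum $1$. We obtain
$$u_i^*\ge\alpha/d,\qquad u^*\cdot(z-x^*)\ge-9\beta\rho/\alpha^2 .$$

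Round $x^*$ upwards to a point $x$ of a grid of mesh $\beta\rho$. Approximate $u^*$ within $\ell^1$-distance $\beta$ by a vector $u$ from a fixed finite set of vectors with sum $1$ and entries at least $\alpha/d$. The number of possible pairs $(x,u)$ is bounded independently of $n$.

By the pigeonhole principle and translation invariance, there is a fixed $u$ with the following property. Along a subsequence, with probability bounded below, there is a set $M'$ of corners in $B(0,2\rho)$ such that:

- some corner is at a point $z\le0$;
- every corner satisfies $u\cdot z\ge-12\beta\rho/\alpha^2=-\varepsilon\alpha\rho/(2d)$;
- every corner in $B(0,\rho)$ has supports in $M'$ in all directions, within distance $\log^2(2\rho)$.

*Bending.* Apply the map $\Phi(z)_i=(1-\varepsilon)z_i+\varepsilon|z_i|$ to the points, leaving the marks unchanged. In each coordinate it is strictly increasing and $1$-Lipschitz, so it preserves (2). A corner of $M'$ with $|z|>\rho$ satisfies
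$$u\cdot\Phi(z)\ge-\frac{\varepsilon\alpha\rho}{2d}+\frac{\varepsilon\alpha\rho}{d}=\frac{\varepsilon\alpha\rho}{2d}.$$
So $\Phi(M')$ is a local $(2\rho,u,\gamma)$-cap with $\gamma=\varepsilon\alpha/(4d)$. The image process is Poisson with intensity at most $\lambda_1$ everywhere, and adding points cannot destroy a cap. ∎

To raise this probability towards $1$, we use the following form of Bourgain's sharp threshold theorem. See [F, Appendix], and [O, §10.5] for general product spaces. The numerical variance bound used there can be replaced by any positive constant.

**Theorem (Bourgain).** For all $K,\zeta>0$ there are $k\in\mathbb N$ and $\tau>0$ with the following property. Let $f$ be a $\{0,1\}$-valued function of finitely many i.i.d. finite-valued variables. Suppose that $\zeta\le\mathbb Ef\le1-\zeta$ and $\sum_i\mathbb E\operatorname{Var}_if\le K$, where $\operatorname{Var}_i$ is the variance in the $i$th variable. Then conditioning on suitable values of at most $k$ variables changes $\mathbb Ef$ by at least $\tau$ in absolute value.

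*Proof of Proposition 11.* Fix $\lambda_1\in(\lambda_d,\lambda)$, and take $u,\gamma$ from Lemma 12. Choose $0<s_0\le\gamma/4$ with $\lambda_1e^{(d+1)s_0}\le\lambda$.

For $0\le s\le s_0$, let $\mathcal E_s$ be the event that there is a set $M$ of corners in $B(0,(1+s)n)$ such that:

- some corner is at a point $z\le sn\mathbf 1$;
- every corner with $u\cdot z<(\gamma-s)n$ has supports in $M$ in all directions, within distance $(1+s)\log^2n$.

Write $P^s=P_{\lambda_1e^s,\,e^s}$ and $F(s)=P^s(\mathcal E_s)$. The function $F$ is nondecreasing. By Lemma 12, $F(0)$ is bounded below along a sequence $n\to\infty$.

The event $\mathcal E_{s_0}$ gives a $(2n,u,\gamma/4)$-cap translated by $s_0n\mathbf 1$. By scaling, it suffices to show that $F(s_0)\to1$ along this sequence. Suppose instead that
$$2\zeta\le F(0)\le F(s_0)\le1-2\zeta$$
for some $\zeta>0$ and arbitrarily large $n$. Below, $o(1)$ refers to $n\to\infty$ through these values, with $\delta=\delta(n)$ tending to $0$ sufficiently fast.

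*Step 1: a point of slow increase.* Let $F_\delta(s)$ be the probability of $\mathcal E_s$ for $\omega_\delta$, with $q=\lambda_1e^s\delta^d$ and $p=e^{-s}\delta$. By Lemma 7, $F_\delta=F+o(1)$ uniformly in $s$.

The function $F_\delta$ is nondecreasing and right-continuous. Put $K=2/s_0$, and choose $s$ maximising $F_\delta(s)-Ks$. Then $s\le s_0/2$, and
$$F_\delta(s+h)\le F_\delta(s)+Kh\qquad\text{for }0\le h\le s_0/2. \tag{4}$$

Let $f$ be the indicator of $\{\omega_\delta\in\mathcal E_s\}$. It depends on finitely many sites, is increasing in $Z$, and is decreasing in $A$. We have
$$\sum_y\mathbb E\operatorname{Var}_yf\le\sum_y\big(q\,\mathbb P(y\text{ is pivotal in }Z)+p\,\mathbb P(y\text{ is pivotal in }A)\big)\le K.$$
For the last inequality, Russo's formula identifies the middle sum with the derivative of $\mathbb Ef$ in the parameter of the measure. This derivative is at most $K$ by (4), since $\mathcal E_s\subset\mathcal E_{s+h}$.

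*Step 2: a bounded set of points that helps.* By Bourgain's theorem, overwriting the states of some $k$ or fewer sites changes $\mathbb Ef$ by at least $\tau$. Here $k$ and $\tau$ do not depend on $n$.

With probability $1-O(n\delta^{d-1})$, none of these sites is closed or lies on a half-line defining a mark of a closed site in $B(0,2n/\delta)$. On this event, overwriting only adds marked points to the relevant configuration. Hence the change in $\mathbb Ef$ is positive.

There is a constant $m=m(d,k,\tau)$ such that the rescaled marks of the added points are all at most $m$ with probability at least $1-\tau/4$. Increase these marks to $m$, and apply Lemma 7. We obtain a deterministic set $Y$ of at most $k$ points, with all marks equal to $m$, such that
$$P^s(\omega\cup Y\in\mathcal E_s)\ge F(s)+\tau/2. \tag{5}$$

*Step 3: sprinkling imitates $Y$.* Put $h=\min\{s_0/2,\tau/(16K)\}$, $R=2\log^2n$ and $\theta=R^{-d}$. Greedily choose $X\subset B(0,hn/2)$ with at least $cn^d$ elements, so that the unit neighbourhoods of the sets $Y+x$, $x\in X$, are disjoint. Here and below, $c>0$ does not depend on $n$.

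Call $x\in X$ *useful* if both of the following hold:

- $\omega\cup(Y+x)$ lies in the translate of $\mathcal E_s$ by $x$;
- for every $y\in Y+x$ and every $j$, no point of $\omega\cap B(y,R)$ has a $j$-height within $\theta$ of $y_j$.

The second condition fails with probability $O(\theta R^{d-1})=o(1)$. By (5), each $x$ is useful with probability at least $F(s)+\tau/4$. Therefore, with probability at least $F(s)+\tau/8$, a fraction at least $\tau/8$ of $X$ is useful.

Let $x$ be useful. For $y\in Y+x$, let $r_j(y)\in[k]$ be the rank of $y_j$ in increasing order among the $j$th coordinates of $Y+x$, with ties broken in a fixed way. Replace each $y$ by any point $y'$ whose marks are all at least $m+1$ and which satisfies
$$\theta\,\frac{r_j(y)-1}{k}<y'_j-y_j<\theta\,\frac{r_j(y)}k\qquad\text{for all }j .$$
This preserves every support relation of range at most $R$:

- Relations within $Y+x$ survive because strict orders are preserved and the arms have grown by at least $1$.
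- Supports of $y$ by points of $\omega$ survive because $y'\ge y$.
- Supports of points of $\omega$ by $y$ survive by the second condition of usefulness.

For large $n$, the resulting configuration therefore lies in $\mathcal E_{s+h}$.

The law $P^{s+h}$ dominates the law of $\omega\cup\omega'$, where $\omega'\sim P_{\lambda_1h}$ is independent of $\omega$. For each $x\in X$, the configuration $\omega'$ contains suitable points $y'$ with probability at least $(c\theta^d)^k$. These events are independent for different $x$. Since $n^d\theta^{dk}\to\infty$, we conclude that
$$F(s+h)\ge F(s)+\tau/8-o(1).$$
This contradicts (4), because $Kh\le\tau/16$. ∎

## 6. Caps block growth

**Proposition 13.** For all $u$ and $\gamma$ there is $\zeta_0>0$ with the following property. Fix $\lambda$, let $q=\lambda p^d$, and put $\pi=\sup_nP_\lambda(\text{there is an }(n,u,\gamma)\text{-cap})$. If $\pi>1-\zeta_0$, then for small $p$ there is almost surely no infinite occupied cluster. If $\pi=1$, then also $\mathbb P(0\text{ is occupied})\to0$ as $p\to0$.

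*Proof.* Fix $n$ such that a cap exists with probability at least $1-\zeta$, where $\zeta$ is small, and let $p\to0$. Let $\ell$ be the largest odd integer not exceeding $\gamma n/(10p)$. Tile $\mathbb Z^d$ by the cubes $C_x=B(\ell x,(\ell-1)/2)$.

*Step 1: safe cubes.* Suppose the lattice configuration, viewed from $\ell(x-\mathbf 1)$ and scaled by $p$, contains a cap $M$. Define
$$H_x=\Big\{y\in\bigcup_{c\in M}O_c:\ u\cdot(y-\ell x)\le5\ell\Big\}.$$
Then $C_x\subset H_x$. Every $c\in M$ for which $O_c$ meets $H_x$ has supports in $M$ in all directions.

All $u_i$ are positive, so there is an integer $K=K(u,\gamma)$ such that $H_x$ and the ball containing the cap lie in $B(\ell x,(K-2)\ell)$. Reflecting about $\ell x$ gives corresponding definitions for each orientation $\sigma\in\{\pm1\}^d$, with $u$ replaced by $\sigma u=(\sigma_iu_i)_i$.

Put $B_x=B(\ell x,K\ell)$. Call $x$ *safe* if the following hold.

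- **(S1)** Such a cap exists in every orientation, and its required inequalities (2) hold with a margin of at least $3$ lattice units.
- **(S2)** No ball of radius $4d$ centred in $B_x$ contains $d+1$ sites of $A$.
- **(S3)** If $z\in B_x$ is closed, then $A\cap B(z,3)=\emptyset$. Moreover, no site of $B_x$ within distance $3$ of an axis-parallel line through $z$ has two sites of $A$ within distance $4d$.

By Lemma 7, (S1) fails with probability at most $2^d\zeta+o(1)$. By union bounds, (S2) and (S3) fail with probability $O(p)$. The range of dependence is bounded in terms of $K$. Hence any $k$ given sites are all unsafe with probability at most $\nu^k$, where $\nu$ can be made arbitrarily small by taking first $\zeta$ and then $p$ small.

*Step 2: a safe slab.* Fix $\sigma$ and $a\in\mathbb R$, and put $h(x)=\sigma u\cdot x-a$. Call a sequence $y_1,\dots,y_k$ of distinct unsafe sites *admissible* if
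$$h(y_1)<8,\qquad h(y_{i+1})<h(y_i)+16-|y_{i+1}-y_i|/K .$$
Let $\psi(x)$ be the supremum of $0$ and of the numbers $h(y_k)+8-|x-y_k|/K$ over all admissible sequences.

Each such number is less than $16k-L/K$, where $L$ is the length of the path $y_1,\dots,y_k,x$. So, for $t\ge0$ and small $\nu$,
$$\mathbb P(\psi(x)>t)\le e^{-t}\sum_{k\ge1}\Big(\nu e^{16}\sum_{y\in\mathbb Z^d}e^{-|y|/K}\Big)^k\le C_K\,\nu e^{-t}. \tag{6}$$
Thus, almost surely, $\psi$ is finite and $(1/K)$-Lipschitz, and $\psi(x)=O(\log|x|)$ as $|x|\to\infty$.

Put $g=h-\psi$ and $\mathcal S=\{x:|g(x)|<8\}$. If $y$ is unsafe and $g(y)<8$, then $y$ is the last term of some admissible sequence, and so $g(y)\le-8$. Hence every site of $\mathcal S$ is safe.

For $x\in\mathcal S$, choose $H_x$ using a cap from (S1), in orientation $\sigma$ if $g(x)\le0$ and in orientation $-\sigma$ otherwise. Let $H=\bigcup_{x\in\mathcal S}H_x$.

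*Step 3: growth inside the slab.* Let $\hat A$ be the closure of $A\cap H$ under the unpolluted two-neighbour rule on $\mathbb Z^d$. We use the rectangle process of [AL]. Starting from finitely many single sites, repeatedly replace two boxes at $\ell^1$-distance at most $2$ by the smallest box containing both. The union of the final boxes contains the closure. A box formed from $k$ sites has $\ell^1$-diameter at most $2(k-1)$.

For a finite subset of $A\cap H$, the first box formed from more than $d$ sites would be formed from at most $2d$ sites. This contradicts (S2), so no such box appears. Therefore:

(‡) Connected subsets of $\hat A$ have diameter at most $4d$. Every site of $\hat A\setminus A$ has two sites of $A$ within distance $4d$.

*Step 4: every occupied site of $H$ lies in $\hat A$.* Suppose not, and let $y\in H\setminus\hat A$ be occupied at the earliest possible time. At least $d$ of its neighbours were occupied earlier. Those in $H$ lie in $\hat A$, so there is at most one of them. Hence $y$ has at least $d-1\ge1$ open neighbours outside $H$.

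Say $y\in H_x$. By symmetry, assume that $\sigma=\mathbf 1$ and $g(x)\le0$.

Suppose first that $u\cdot(y-\ell x)\ge4\ell$. Then each neighbour of $y$ lies in a cube $C_{x'}$ with $|x'-x|\le K$ and $3\le u\cdot(x'-x)\le6$. So $2\le g(x')-g(x)\le7$, and $x'\in\mathcal S$. All neighbours of $y$ then lie in $H$, a contradiction.

So $u\cdot(y-\ell x)<4\ell$, and all upper neighbours of $y$ lie in $H_x$. Take a corner $c=(z,J)$ of the cap with $y\in O_c$. At most one lower neighbour of $y$ lies in $O_c\cup\{z\}$. By the definition of $O_c$, this forces
$$y=z+w+te_j,\qquad w\in E(J,j),\quad t\ge1,$$
for some $j$, with $y-e_j\in O_c\cup\{z\}$.

Let $c'$, at $z'$, be a $j$-support of $c$ as in (S1). If $y_j\ge z'_j+2$, then all lower neighbours of $y$ lie in $O_{c'}$, and hence in $H_x$. This is impossible. Therefore $t\le z'_j+1-z_j\le a_j(c)-2$.

Consider the $d+1$ sites $y\pm e_j$ and $y+e_l$ for $l\ne j$. None of them is in $A$, by the definition of $a_j(c)$ and the first part of (S3). None is in $\hat A$, by (‡) and the second part of (S3). Each of them is closed or lies in $H$, so none was occupied before $y$. This leaves only $d-1$ neighbours, a contradiction.

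*Step 5: conclusion.* The function $g$ changes by at most $2$ between $\ast$-adjacent sites. So a path from a cube with $g\le-8$ to a cube with $g\ge8$ visits a cube with $|g|\le1$. All cubes $\ast$-adjacent to this one lie in $H$. By Step 4 and (‡), such a path cannot be entirely occupied once $\ell$ is large.

Take $a=8$, so that $g(0)\le-8$, and apply this for all $2^d$ choices of $\sigma$. The occupied cluster of the origin meets only cubes $C_x$ with
$$\sum_iu_i|x_i|<16+\max_\sigma\psi_\sigma(x).$$
The right side is $O(\log|x|)$, so this cluster is almost surely finite. By translation invariance, all occupied clusters are finite.

Finally take $a=0$. By (6), $0\in\mathcal S$ with probability at least $1-C_K\nu$. In that case, by Step 4 and (‡), the origin is occupied only if $A$ meets $B(0,4d)$. Hence
$$\limsup_{p\to0}\mathbb P(0\text{ is occupied})\le C_K\nu.$$
If $\pi=1$, then $\nu$ can be taken arbitrarily small with $K$ fixed. ∎

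*Proof of Theorem 1.* Part 1 was proved in Section 4. Part 2 follows from Propositions 11 and 13. Lemma 8 gives $\lambda_d>0$. It remains to show that $\lambda_d<\infty$.

Put $u=\mathbf 1/d$ and $\gamma=1/(8d)$. As $\lambda\to\infty$, with probability tending to $1$ the configuration contains:

- a point in $(-\gamma,0)^d$ with all marks at least $1$;
- for each $j$, a point with $z_j\in(1/2,3/4)$ and $z_l\in(-2\gamma,-\gamma)$ for all $l\ne j$.

The latter points support the first and satisfy $u\cdot z\ge\gamma$. Corners at these points therefore form a $(1,u,\gamma)$-cap. By Proposition 13, for large $\lambda$ and small $p$ there is no infinite occupied cluster when $q=\lambda p^d$. By Section 4, such a $\lambda$ is at least $\lambda_d$. ∎
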